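# The Typical Number of Nash Equilibria of a Random Two-Player Game

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mean number of Nash equilibria of a Gaussian game can be computed by McLennan's methods for multihomogeneous systems. This paper determines, on the exponential scale, the number of equilibria of a typical game. Theorem 1 states that an $n\times n$ game with independent Gaussian payoffs has $\exp((\Sigma^*+o(1))n)$ equilibria with probability tending to one, where $\Sigma^*$ is a positive constant given by a variational formula of Parisi type. It also describes the probabilities and payoffs of almost all of these equilibria. Theorem 2 shows that exponentially many approximate equilibria force as many exact ones. Theorem 3 computes the free energy of a smoothed form of the equilibrium conditions.

## 1. Introduction

Shub and Smale [SS93] showed that an invariant Gaussian system of homogeneous equations has, on average, as many real roots as the square root of its Bezout number. McLennan [McL02] carried their computation over to multihomogeneous systems, with a question from game theory in mind. Games with very many Nash equilibria exist [MM97], but they are specially constructed, and one would like to know how many equilibria an ordinary game has. He obtained a formula for the mean number of equilibria of a Gaussian game [McL05]. McLennan and Berg [MB05] showed that for two players with $n$ strategies each the mean is $\exp((0.2816\ldots+o(1))n)$, as predicted in [BW99].

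The mean of an exponentially large quantity may be dominated by rare games. For the homogeneous systems of [SS93], Subag [Sub23] excludes this by a second moment computation. For games there is an obstruction: mixed strategies are nonnegative vectors, so different equilibria are positively correlated. Berg [Ber00] studied the typical number by the nonrigorous replica method, and Ros et al. [RRB+23] did the same for Lotka–Volterra systems. The rigorous counts in [McL05, MB05], and the recent one for neural networks in [Tou26], concern the mean.

This paper finds the typical growth rate for two players. Theorem 1 says that $n^{-1}\log N$, where $N$ is the number of equilibria, converges in probability to a positive constant, and it gives a formula for that constant. The formula is an optimization over monotone paths. We do not evaluate it numerically, nor decide whether constant paths, which correspond to the replica symmetric ansatz, are optimal.

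The proof has two main parts. The first passes from approximate to exact equilibria. There are as many equations as unknowns and the Jacobians have many small singular values, so an approximate solution need not lie near an exact one. Theorem 2 shows that an exponentially large family of approximate solutions nevertheless yields as many exact ones. We reveal one column of each payoff matrix along a Brownian motion, and follow the sum of the $\beta$th powers of the conditional probabilities that the various supports succeed. Different supports are sensitive to different directions, and for large $\beta$ this prevents the sum from falling. The computation is related to Neveu's proof of hypercontractivity [Nev76].

The second part, Theorem 3, measures the set of approximate equilibria. This is a nonconvex spin glass problem in which each site carries both a variable and a constraint. The plan follows recent work on nonconvex models [CIM26] and on the perceptron [Ope26]. One bound comes from an adaptive interpolation [BM19] at Mourrat's contact points [Mou21]. The other comes from the cavity method [ASS03] and the critical point relation of [CM25]. They meet because of a concavity property that holds once the empirical law of the spins is fixed, which is due to Boursier and Mourrat [BoM26] for Ising spins and to Chen, Ho and Issa [CHI26] in general. Our energy is quadratic in the Gaussian variables, so the free energy formulas of those papers do not apply, and we prove what is needed, including the concavity.

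Section 2 describes the game, Section 3 defines the functional in the formula, and Section 4 states Theorem 1. Section 5 proves Theorem 2, and Sections 6–8 prove Theorem 3. Section 9 combines them, and Section 10 shows that the rate is positive.

## 2. Games and Profiles

Let $A_1,A_2$ be independent $n\times n$ matrices with independent $N(0,1/n)$ entries. The opponent of player $j$ is $j'$. A mixed strategy is a vector $x\in\mathbb R^n_{\ge0}$, normalized so that $\sum_i x_i=n$. The pair $(x_1,x_2)$ is a *Nash equilibrium* if each $x_j$ is supported on the maximal coordinates of $A_jx_{j'}$. Almost surely the two supports of an equilibrium have the same size, every best response is used, and each pair of supports $S=(S_1,S_2)$ carries at most one equilibrium. Let $N$ be the number of equilibria.

We encode a strategy and its payoff vector in a single vector, as in [KM86]. For $w\in\mathbb R^n$ define $v$ by $\sum_i(w_i-v)_+=n$, and put
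$$x(w)=(w-v)_+,\qquad u(w)=\min(w,v).$$
Since $x(w)$ is the projection of $w$ on the simplex, both maps are 1-Lipschitz. Equilibria correspond bijectively to the solutions of
$$u(w_j)=A_j\,x(w_{j'})\qquad(j=1,2).\tag{1}$$

The *profile* of $w$ is the pair consisting of the empirical law of its coordinates and the number $|x(w)|^2/n$. To describe limits of these, let $\nu$ be any law on $\mathbb R$ with finite second moment, and define $v$ by $\int(w-v)_+\,d\nu=1$. Put $\rho=\nu(v,\infty)$, let $\mu$ be the law under $\nu$ of
$$\sigma=(\xi,u):=\big((w-v)_+-1,\ \min(w,v)\big),$$
and put $V=\int\xi^2d\mu$. A *profile* is a pair $(\nu,Q)$ such that
$$b:=Q-V\ge1 .$$
Here $\rho$ is the fraction of strategies in use, and $b-1$ is the part of $|x|^2/n$ carried by a vanishing fraction of them. Profiles are topologized by the Wasserstein distance $W_1$ in $\nu$ and the usual distance in $Q$. The set on which $Q$ and $\int w^2d\nu$ are at most a given constant is compact. We write $\mathrm{Ent}(\nu)$ for the differential entropy, which is $-\infty$ if $\nu$ has no density.

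Throughout, $\varphi_\Delta$ is the density of $N(0,\Delta I)$ in any dimension, and "with high probability" means with probability tending to one as $n\to\infty$.

## 3. A Functional of Two Paths

A *path* is a nondecreasing right-continuous step function $q:[0,1)\to[0,\infty)$ with rational breakpoints. For suitable $K$, any given finite collection of paths is constant on the intervals $[\zeta_k,\zeta_{k+1})$, where $\zeta_k=k/(K+1)$. The values of $q$ are then denoted by $q_0,\dots,q_K$, and $q_{-1}=0$. The *field with path $q$* built from $z_0,\dots,z_K$ is $\sum_k\sqrt{q_k-q_{k-1}}\,z_k$.

Let $\mu$ be a law for $\sigma=(\xi,u)\in\mathbb R^2$ with finite second moment, and let $q,h$ be paths with $q_K<Q$. Let $Z$ and $Y$ be the fields with paths $q$ and $h$ built from the first and second coordinates of $z_0,\dots,z_K\in\mathbb R^2$. Put
$$H=\log\varphi_{Q-q_K}(u-Z)+\xi Y-\tfrac12h_K\xi^2 .$$
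For a joint law of $(z_0,\dots,z_K,\sigma)$, let $D_k$ be the relative entropy of $(z_0,\dots,z_k)$ with respect to standard Gaussian measure. Let $D_{K+1}$ be the relative entropy of the whole law with respect to the product of Gaussian measure and $\mu$. Define
$$\Psi(\mu,Q;q,h)=\sup\Big\{\mathbf EH-D_{K+1}-\sum_{k=1}^K\Big(\frac1{\zeta_k}-\frac1{\zeta_{k+1}}\Big)D_k\Big\},\tag{2}$$
the supremum being over laws with $D_{K+1}<\infty$ under which $z_0$ is standard Gaussian and $\sigma$ has law $\mu$.

This is the dual form of Parisi's recursion. We recall the recursion for a general energy $H(\sigma,z_0,\dots,z_K)$, with the $z_k$ of any dimension and $\mu$ any finitely supported reference law:
$$X_K=\log\int e^Hd\mu,\qquad X_{k-1}=\zeta_k^{-1}\log\mathbf E_{z_k}e^{\zeta_kX_k}.$$
The *tilted law* has density $\exp(H-\zeta_1\sum_{k=0}^KX_k)$ with respect to the product of Gaussian measure and $\mu$. Conditional expectation under it, given $z_0,\dots,z_k$, is written $\mathbf E_k$. Any further disorder is counted as part of $z_0$. The following facts are standard; see [Pan13] for (R2) and (R3).

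**(R1)** $\mathbf EX_0$ is the maximum of the bracket in (2) when the law of $\sigma$ is left free, and the tilted law attains it. $X_0$ is convex in $H$, with derivative $\mathbf E_0$. By Jensen's inequality, $X_0$ lies between the untilted average of $H$ and the logarithm of the untilted average of $e^H$, given $z_0$, and
$$\mathbf E_0e^{\zeta_1H'}\le\exp\big(\zeta_1(X_0[H+H']-X_0[H])\big).\tag{3}$$

**(R2)** Attach independent copies of $z_k$ to the vertices of depth $k$ of an infinitely branching tree. Give the leaves $\alpha$ the weights $c_\alpha$ of the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_K$. Then $\mathbf EX_0=\mathbf E\log\sum_\alpha c_\alpha\int e^Hd\mu$. Let $\langle\cdot\rangle$ be the associated Gibbs measure. Under $\mathbf E\langle\cdot\rangle$ one sample has the tilted law. For two samples, the depth $k$ of the last common ancestor is uniform on $\{0,\dots,K\}$. Given $k$, they are copies of the tilted law that are conditionally independent given $z_0,\dots,z_k$.

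**(R3)** Let $\langle\cdot\rangle$ be any random probability measure, and let $\Xi>0$ satisfy $\mathbf E\langle\Xi^2+\log^2\Xi\rangle\le C$. Then $\mathbf E\log\langle\Xi\rangle$, and averages of bounded functions under the measure reweighted by $\Xi$, are uniformly approximated by replacing $\langle\cdot\rangle$ with an average over many samples. They therefore depend continuously on the joint laws of $\Xi$ and of those functions at finitely many samples.

Return to the energy in (2), with $\mu$ finitely supported, and let $\Phi(f)=\mathbf EX_0[H+f(\sigma)]$. By (R1),
$$\Phi(f)=\max_{\mu'}\Big\{\Psi(\mu',Q;q,h)+\int f\,d\mu'-D(\mu'|\mu)\Big\},\tag{4}$$
where $D(\cdot|\cdot)$ is relative entropy, and the maximum is attained at the tilted law of $\sigma$. The convex function $\Phi(f)-\int f\,d\mu$ is coercive modulo constants. At its minimizer the tilted law of $\sigma$ is $\mu$, so
$$\Psi(\mu,Q;q,h)=\min_f\Big\{\Phi(f)-\int f\,d\mu\Big\}.\tag{5}$$
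With $y=(u-Z)/(Q-q_K)$, Gaussian integration by parts gives
$$d\Phi=-\frac{\zeta_1}2\sum_{k=0}^K\Big(\mathbf E(\mathbf E_ky)^2\,dq_k+\mathbf E(\mathbf E_k\xi)^2\,dh_k\Big).\tag{6}$$

**Lemma 3.1:** *Restrict attention to $Q-q_K\ge\varepsilon>0$, with $Q$ and $\int|\sigma|^2d\mu$ bounded.*

*(a) For bounded $h$, $\Psi$ is continuous in $Q$ and $W_2$-continuous in $\mu$, uniformly in all arguments and in $K$.*

*(b) $\Psi$ does not depend on the choice of $K$, and it is Lipschitz in $q\in L^1$ with a constant independent of $h$.*

**Proof:** (a) The product law gives a value at least $-C$, while $\mathbf E(Y^2+Z^2)\le C(1+D_{K+1})$ for every law. Hence nearly optimal laws have $\mathbf E(Y^2+Z^2)\le C$. Given such a law, replace $\sigma$ by $\sigma'$ using the kernel of an optimal coupling of $\mu$ and $\mu'$. No relative entropy increases, and $\mathbf EH$ changes by at most $CW_2(\mu,\mu')$. A change of $Q$ only affects $\mathbf EH$.

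(b) By (a) we may assume that $\mu$ has finite support. Independence of $K$ is then clear from (5). Take the optimal law in (2) and replace the first coordinates of the $z_k$ by independent standard Gaussians. No relative entropy increases, so optimality gives $\mathbf E(u-Z)^2\le\int u^2d\mu+Q$. Now apply (6) at the minimizer in (5). ∎

## 4. The Formula for the Rate

Given laws $\mu_j$ and numbers $Q_j,b_j$, define, for paths $q=(q_j)_j$ and $h=(h_j)_j$,
$$\mathcal P(q,h)=\sum_j\Big[\Psi(\mu_j,Q_{j'};q_{j'},h_j)+\frac12\int_0^1h_j\,(q_j-b_j)\Big].\tag{7}$$
A pair of profiles $\theta=(\nu_j,Q_j)_{j=1,2}$ supplies these data. Put
$$P(\theta)=\inf_{0<q_j<Q_j}\ \sup_h\ \mathcal P(q,h).$$
If $\rho_1=\rho_2=\rho$, put
$$\Sigma(\theta)=\mathrm{Ent}(\nu_1)+\mathrm{Ent}(\nu_2)+\rho\log(\rho/e)+P(\theta),$$
and otherwise put $\Sigma(\theta)=-\infty$. Let $\Sigma^*=\sup_\theta\Sigma(\theta)$.

**Theorem 1:**

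*(a) $\Sigma^*>0$, and $n^{-1}\log N\to\Sigma^*$ in probability.*

*(b) Let $\delta>0$, and let $O$ be an open set containing every $\theta$ with $\Sigma(\theta)\ge\Sigma^*-\delta$. With high probability, all but an exponentially small fraction of the equilibria have their pair of profiles in $O$.*

The proof is completed in Sections 9 and 10.

**Remark:** The rate of the mean is recovered by letting $q\to0$, when $h=0$ is optimal and $\Psi=\int\log\varphi_Q(u)\,d\mu$. Maximizing the resulting expression over profiles gives
$$\Sigma^*\le2\max_v\log\Big(\int_{-\infty}^v\varphi_1+\sqrt{\pi/2}\,\varphi_1(v)\Big)=0.2816\ldots,$$
which is the constant of [MB05].

## 5. From Approximate to Exact Equilibria

Fix a constant $C$ and a function $\omega$ with $\omega(\kappa)\to0$ as $\kappa\to0$. A *$\delta$-approximate equilibrium* is a pair $w=(w_1,w_2)$ such that:

- $|w|^2\le Cn$, and $x(w_1)$ and $x(w_2)$ have supports of equal size;
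- each equation in (1) holds with error at most $\delta\sqrt n$;
- for each $\kappa\ge\delta$, at most $\omega(\kappa)n$ pairs $(j,i)$ satisfy $|w_{ji}-v_j|\le\kappa$.

**Theorem 2:** *Let $c>0$. Suppose that for every $\delta>0$, with high probability, at least $e^{cn}$ pairs of supports carry a $\delta$-approximate equilibrium. Then for every $c'<c$, with high probability, $N\ge e^{c'n}$.*

The first lemma contains the main idea.

**Lemma 5.1:** *Let $p_i(\tau)\in(0,1]$ be finitely many martingales with $dp_i=p_i\,a_i\cdot dB$, where $B$ is a Brownian motion. Let $\beta\ge1$ and $\mathcal Z=\sum_ip_i^\beta$. Let $\langle\cdot\rangle$ be the average with weights $p_i^\beta/\mathcal Z$, and let $\operatorname{Var}a=\langle|a|^2\rangle-|\langle a\rangle|^2$. Suppose that whenever $\mathcal Z\ge100$,*
$$\langle|a|^2\rangle\le\tfrac\beta2\operatorname{Var}a+e(\tau),$$
*where $e\ge0$ is deterministic. Then for $100\le z<\mathcal Z(0)$,*
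$$\mathbf P(\inf\mathcal Z<z)\le(z/\mathcal Z(0))^{1/\beta}\exp\textstyle\int e.$$

**Proof:** By Itô's formula the drift of $\mathcal Z^{-1/\beta}$ is $\mathcal Z^{-1/\beta}\big(\langle|a|^2\rangle-\frac{\beta+1}2\operatorname{Var}a\big)$. Thus $\mathcal Z^{-1/\beta}\exp(-\int_0^\tau e)$, stopped when $\mathcal Z=z$, is a supermartingale. ∎

Put $d_k=k!/n^k$, so that $n^{-1}\log d_k\to\rho\log(\rho/e)$ when $k/n\to\rho$.

**Lemma 5.2:** *Consider at most $5^n$ square matrices $G$, each of some order $k\le n$ and each with independent $N(0,1/n)$ entries. For every $\eta>0$ there is an integer $i_0$ such that, with high probability, all of them satisfy:*

*(a) $\det(G^TG+\eta^2I)\le d_ke^{3\eta n}$;*

*(b) the Gram determinant of the first $(k-i_0)_+$ rows is at least $d_ke^{-\eta n}$.*

**Proof:** Expansion in minors gives
$$\mathbf E\det(G^TG+\eta^2I)=d_k\sum_l\binom kl\frac{(n\eta^2)^l}{l!}\le d_ke^{2\eta n}.$$
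The logarithm of this determinant is $\eta^{-1}$-Lipschitz in the standardized entries, so (a) fails with probability at most $e^{-\eta^4n^2/2}$.

The determinant in (b) is a product of independent variables $\chi_i^2/n$, $i_0<i\le k$. If $i_0=2m$, its moment of order $-m$ is at most $n^{O(1)}d_k^{-m}$. Take $m>2/\eta$ and use Markov's inequality. ∎

**Proof of Theorem 2:** Constants are chosen in the order $\gamma,\beta,\kappa,L,\eta,\varepsilon,\delta$, with $\beta$ and $L$ large and the others small. Let $\|A_j\|\le3$, as holds with high probability.

*Step 1: a linear system for each support.* Give each player a further strategy $0$, with new $N(0,1/n)$ payoffs. It suffices to count the equilibria of this larger game. Let $S_1,S_2\subset\{1,\dots,n\}$ have size $k$. We look for an unnormalized equilibrium with supports $S_j\cup\{0\}$ that puts weight $\sqrt{\varepsilon n}$ on strategy $0$. The unknowns are
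$$s_{j0}=\sqrt{n+1}\,v_j,\qquad s_{ji}=x_{ji}\ \ (i\in S_j),\qquad s_{ji}=v_j-u_{ji}\ \ (i\notin S_j\cup\{0\}).$$
They must lie in $\mathcal O=\{s:s_{ji}>0\text{ for }i\ge1\}$ and satisfy $J_Ss=B_\varepsilon$, where
$$(J_Ss)_j=v_j\mathbf 1-\sum_{i\notin S_j\cup\{0\}}s_{ji}e_i-\sum_{l\in S_{j'}}s_{j'l}A_je_l,\qquad B_\varepsilon=(\sqrt{\varepsilon n}\,A_je_0)_{j=1,2}.$$
We regard $B_\varepsilon$ as the endpoint of a Brownian motion independent of all the $J_S$.

Let $G_{S,j}$ consist of the columns $S_{j'}$ of $A_j$, projected on the vectors with sum zero supported on $S_j\cup\{0\}$. In an orthonormal basis this is a $k\times k$ matrix with independent $N(0,1/n)$ entries. If $k\ge c_0n$, then $J_S$ is, in suitable orthonormal bases, the product of $\operatorname{diag}(I,G_{S,1},G_{S,2})$ and a block triangular matrix whose norm and inverse norm are bounded.

Write $A_j=(1-n^{-2})^{1/2}A_j^\flat+n^{-1}A_j^\sharp$ with independent copies, and apply the hypothesis to the $n\times n$ blocks of the $A_j^\flat$. This gives $e^{cn}$ pairs $S$, each with a point $s_S\in\overline{\mathcal O}$. For small $c_0$, at most $e^{cn/2}$ of them have $k<c_0n$, and we discard these. For the others $v_j=O(1)$. Given those blocks, each remaining $S$ satisfies
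$$|J_Ss_S|\le3\delta\sqrt n,\qquad \sigma_{\min}(G_{S,j})\ge n^{-4}\tag{8}$$
with probability tending to one uniformly. For the second assertion we use [SST06, Theorem 3.3]: a fixed $k\times k$ matrix plus independent $N(0,s^2)$ entries has $\sigma_{\min}\le t$ with probability at most $2.35\,t\sqrt k/s$.

Keep the pairs that satisfy (8). Select greedily among them a family $\mathcal S$ in which any two satisfy $|S_1\triangle S_1'|+|S_2\triangle S_2'|\ge\gamma n$. With high probability $|\mathcal S|\ge e^{(c-o_\gamma(1))n}$. For $S\in\mathcal S$ and $\tau<\varepsilon$ put
$$p_S(\tau)=|\det J_S|\int_{\mathcal O}e^{-L|s-s_S|^2}\varphi_{\varepsilon-\tau}(J_Ss-B_\tau)\,ds.\tag{9}$$
This is a martingale, bounded by the conditional probability that $B_\varepsilon\in J_S\mathcal O$. Let $a_S$ be its logarithmic gradient in $B_\tau$.

*Step 2: the gradients point in different directions.* Call $S$ *alive* if $p_S\ge e^{-n}$. Let $\bar s$ be the mean of the log-concave law proportional to the integrand in (9). Under this law $e^{L|s-s_S|^2}$ has mean at most $1/p_S$. So $|\bar s-s_S|^2\le n/L$ if $S$ is alive. Integration by parts gives
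$$J_S^Ta_S=\varrho-2L(\bar s-s_S),$$
where $\varrho_{j0}=0$ and, for $i\ge1$, $\varrho_{ji}$ is the density of $s_{ji}$ at $0$. The survival function of $s_{ji}$ is log-concave, so $\varrho_{ji}\le1/\bar s_{ji}$.

Call $(j,i)$ with $i\ge1$ *bad* if $\bar s_{ji}<\kappa/2$. Choose $\kappa$ and $L$ with $\omega(\kappa)+4/(L\kappa^2)\le\gamma/20$. An alive $S$ then has at most $\gamma n/20$ bad indices, and the other coordinates of $J_S^Ta_S$ form a vector of norm at most $C'\sqrt n$, where $C'$ depends only on $\gamma,\kappa,L$. Up to sign, these coordinates include the $(a_S)_{ji}$ with $i\notin S_j\cup\{0\}$ and the $(A_j^T(a_S)_j)_l$ with $l\in S_{j'}$, bad indices excepted.

Let $S\ne S'$ be alive, and call an index bad if it is bad for either. Let $I$ consist of $0$, the set $S_j\cap S_j'$, and the bad indices of player $j$. Let $I'$ be $S_{j'}\cup S'_{j'}$ with the bad indices removed. Then both $(a_S)_j$ outside $I$ and $A_j^T(a_S)_j$ on $I'$ have norm at most $3|a_S-a_{S'}|+2C'\sqrt n$. Moreover
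$$|S_{j'}\cup S'_{j'}|-|S_j\cap S_j'|=\tfrac12\big(|S_1\triangle S_1'|+|S_2\triangle S_2'|\big),$$
so $|I'|\ge|I|+\gamma n/4$.

A Gaussian matrix with these dimensions has $\sigma_{\min}\le t$ with probability at most $(Ct/\gamma)^{\gamma n/4}$ [CD05, Section 4]. For small $t$ this beats the number of pairs $(I,I')$. With high probability, therefore,
$$|a_S|^2\le C_\gamma|a_S-a_{S'}|^2+C''n\tag{10}$$
for all alive $S\ne S'$ at all times. Here $C_\gamma$ depends only on $\gamma$, and $C''$ only on $\gamma,\kappa,L$.

Put $\beta=\max(4,8C_\gamma)$ and suppose that $\mathcal Z=\sum_Sp_S^\beta\ge100$. The alive pairs other than any given one have total weight at least $1/2$. By (10), the alive pairs contribute at most $4C_\gamma\operatorname{Var}a+C''n$ to $\langle|a|^2\rangle$. The Gaussian entropy inequality gives $|a_S|^2\le2\log(1/p_S)/(\varepsilon-\tau)$, so the remaining pairs contribute at most $e^{-n}/(\varepsilon-\tau)$. Thus Lemma 5.1 applies up to the time $\tau_1=\varepsilon-e^{-n^2}$, with $\int e\le C''\varepsilon n+o(1)$.

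*Step 3: the initial values.* Write $J=J_S$. By (8) and Lemma 5.2,
$$|\det J|\,\det(J^TJ+\eta^2I)^{-1/2}\ge e^{-C\eta n}.$$
Put $r=\sqrt\varepsilon/\eta$. Obtain $s'$ from $s_S$ by raising to $r$ each coordinate with $i\ge1$ that is below $r$. Then $|s'-s_S|^2\le r^2\omega(r)n$.

Restrict (9) to the points $s'+t$ with $|t_{ji}|<s'_{ji}$ for $i\ge1$. This region is symmetric in $t$, so Jensen's inequality removes the terms linear in $t$. If $2L\varepsilon\le\eta^2$ we obtain
$$p_S(0)\ge\exp\Big(-L|s'-s_S|^2-\frac{|Js'|^2}{2\varepsilon}-C\eta n\Big)\,\mathbf P\big(|t_{ji}|<s_{ji}'\text{ for }i\ge1\big),$$
where now $t$ is centered Gaussian with covariance $\varepsilon(J^TJ+\eta^2I)^{-1}\preceq r^2I$.

All these $s'_{ji}$ are at least $r$, and all but $\omega(\sqrt r)n$ are at least $\sqrt r$. By Šidák's inequality the probability is at least $e^{-o_r(1)n}$. Also $|Js'|^2/\varepsilon\le C(\delta^2/\varepsilon+\omega(r)/\eta^2)n$. Taking $\eta$, then $\varepsilon$, then $\delta$ small, we get $p_S(0)\ge e^{-\gamma n/\beta}$ and $C''\varepsilon<\gamma/2\beta$.

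*Step 4: conclusion.* Lemma 5.1 now gives $\mathcal Z(\tau_1)\ge e^{-2\gamma n}|\mathcal S|$ with high probability. The cones $J_S\mathcal O$ have at most $2n4^n$ facets in all. With high probability $B_{\tau_1}$ is farther than $e^{-n^2/4}$ from each of their hyperplanes, and $B_\varepsilon$ is closer than this to $B_{\tau_1}$. In that event every $S$ alive at time $\tau_1$ has $B_\varepsilon\in J_S\mathcal O$. Hence $N\ge\mathcal Z(\tau_1)-1$, and $\gamma$ was arbitrary. ∎

## 6. Concavity

The property proved here is a form of the convexity of the constrained initial condition in [CHI26].

**Lemma 6.1:** *Let $\mu$ be a law with full support on a finite set, and let $(g_\sigma)$ be centered Gaussian with covariance $\Gamma$. Then*
$$\min_f\Big\{\mathbf E\log\int e^{g_\sigma+f(\sigma)}d\mu-\int f\,d\mu\Big\}$$
*is a concave function of $\Gamma$.*

**Proof:** The function is continuous. It suffices to find, at each nonsingular $\Gamma$ and along each line through it, an upper bound that touches the function and has nonpositive second derivative there.

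After a linear change of variables, $\sigma\in\mathbb R^d$ and $g_\sigma=\sigma\cdot z$, where $z$ has covariance $I+tB$. Let $f$ be optimal at $t=0$, and use $f+ta$ as a trial function. Give $(z,\sigma)$ the tilted law at $t=0$. Put $\bar\sigma=\sigma-\mathbf E(\sigma|z)$, $D=\operatorname{Cov}(\sigma|z)$ and $U=\frac12\bar\sigma\cdot B\bar\sigma$. The heat equation expresses the second derivative of the upper bound through cumulants of orders two to four, and these combine to give
$$\mathbf E\operatorname{Var}(a+U\,|\,z)-\tfrac12\mathbf E\operatorname{tr}(BD)^2.\tag{11}$$
The minimum over $a$ of the first term is the squared $L^2$ distance from $U$ to the space $\mathcal A$ of sums of a function of $\sigma$ and a function of $z$.

Let $\chi(\sigma,z)$ be smooth and compactly supported, and put
$$\mathbf v=\nabla\chi-\mathbf E(\nabla\chi|z),\qquad\psi=-\operatorname{div}\mathbf v+\mathbf v\cdot(z-\bar\sigma).$$
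The conditional law of $z$ given $\sigma$ has a potential with gradient $z-\bar\sigma$ and Hessian $I+D$. Integration by parts gives
$$\mathbf E\psi U=-\mathbf E\,\mathbf v\cdot DB\bar\sigma,\qquad\mathbf E\psi^2=\mathbf E\big[\operatorname{tr}(\nabla\mathbf v)^2+\mathbf v\cdot(I+D)\mathbf v\big].$$
Differentiating $\mathbf E(\mathbf v|z)=0$ gives $\mathbf E(\nabla\mathbf v|z)=-M$, where $M=\mathbf E(\mathbf v\bar\sigma^T|z)$. The matrix $\nabla\mathbf v+M$ is symmetric. Letting primes denote a conditionally independent copy given $z$, we find
$$\mathbf E\psi^2\ge\mathbf E[\operatorname{tr}M^2+\mathbf v\cdot D\mathbf v]=\tfrac12\mathbf E(\mathbf v\cdot\bar\sigma'+\mathbf v'\cdot\bar\sigma)^2,$$
$$-2\,\mathbf E\psi U=\mathbf E\big[(\bar\sigma\cdot B\bar\sigma')(\mathbf v\cdot\bar\sigma'+\mathbf v'\cdot\bar\sigma)\big].$$
By the Cauchy–Schwarz inequality, $(\mathbf E\psi U)^2\le\frac12\mathbf E\operatorname{tr}(BD)^2\cdot\mathbf E\psi^2$. So (11) is nonpositive for the best $a$, provided that the functions $\psi$, which lie in $\mathcal A^\perp$, are dense there.

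Suppose that $\phi\in L^2$ is orthogonal to every $\psi$. The differences $\phi(\sigma,\cdot)-\phi(\sigma_0,\cdot)$ solve a strongly elliptic system with smooth coefficients, so they are smooth. Testing against these differences multiplied by $\lambda(z)^2$, where $\lambda$ is a cutoff, gives
$$\mathbf E[\lambda^2\operatorname{tr}\operatorname{Cov}(\nabla\phi|z)]\le4\,\mathbf E[|\nabla\lambda|^2\operatorname{Var}(\phi|z)].$$
The right side can be made to tend to zero as $\lambda\uparrow1$. Hence the differences are constant and $\phi\in\mathcal A$. ∎

**Proposition 6.2:** *If $\mu$ has finite support, $\Psi(\mu,Q;q,h)$ is concave in $h$.*

**Proof:** First we remove the term $-Z^2/2(Q-q_K)$ from the recursion. If $\Delta'=\Delta+\zeta s^2$, completing the square gives
$$\mathbf E_z\,e^{-\zeta(Z+sz)^2/2\Delta}\,F\Big(\frac{Z+sz}\Delta\Big)=\sqrt{\frac\Delta{\Delta'}}\;e^{-\zeta Z^2/2\Delta'}\;\mathbf E_zF\Big(\frac Z{\Delta'}+\frac{sz}{\sqrt{\Delta\Delta'}}\Big).$$
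Apply this at each level, and absorb functions of $\sigma$ into $f$. Up to a term affine in $h$, $\Psi$ is then given by (5) for the energy $\xi Y+u\tilde Z$, where the path of the field $\tilde Z$ depends only on $q$ and $Q$.

Now take the $m$-ary tree of depth $K$, with independent centered Gaussian energies of variance $2\zeta_k^{-2}\log m$ at depth $k$. As $m\to\infty$, the genealogy of samples from its Gibbs measure converges in law to that of the Ruelle cascade [BK04]. By (R3), the corresponding functions $\Phi_m(f)$ converge to $\Phi(f)$. By convexity and coercivity, so do the minima in (5).

For fixed $m$ the total energy is a Gaussian process in $(\sigma,\alpha)$ whose covariance is affine in $h$. Apply Lemma 6.1 to the product of $\mu$ and the uniform law on the leaves. By symmetry and convexity, the minimizing $f$ may be taken to depend on $\sigma$ alone. Thus each approximating minimum is concave in $h$. ∎

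## 7. The Smoothed Conditions

For use in Section 10 we allow $\ell\ge2$ players arranged in a cycle, with $j'=j+1$ modulo $\ell$ and independent matrices $A_j$. Fix $\varepsilon>0$ and $b_j\ge0$, and let $g_j$ be independent standard Gaussian vectors. Given $\sigma_j=(\xi_j,u_j)\in(\mathbb R^2)^n$, put
$$\mathcal Z_n=\operatorname*{avg}_{\pi_1,\dots,\pi_\ell}\ \prod_j\varphi_\varepsilon\big(\pi_ju_j-A_j\pi_{j'}\xi_{j'}-\sqrt{b_{j'}}\,g_j\big),\qquad f_n=\frac1n\mathbf E\log\mathcal Z_n,\tag{12}$$
where the $\pi_j$ range over permutations of the coordinates.

Two elementary facts hold when $|\sigma|^2=O(n)$. First, $n^{-1}\log\mathcal Z_n$ is Lipschitz in $\sigma/\sqrt n$ and in the $\sqrt{b_j}$, with constant $C(1+\sum_j\|A_j\|^2+|g|^2/n)$. Second, it differs from $f_n$ by more than a fixed amount only with exponentially small probability. This follows from Gaussian concentration on the convex set where $\|A_j\|\le3$ and $|g_j|\le2\sqrt n$.

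**Theorem 3:** *Suppose that the empirical law of $\sigma_j$ converges in $W_2$ to $\mu_j$, and put $Q_j=b_j+\int\xi^2d\mu_j+\varepsilon$. Then*
$$f_n\to\inf_q\sup_h\mathcal P(q,h).$$
*The infimum may be taken either over $0\le q_j\le Q_j-\varepsilon$ or over $b_j\le q_j\le Q_j-\varepsilon$.*

Until the end of Section 8 we assume that each $\mu_j$ has finite support and that the coordinates of $\sigma_j$ lie in it. We embed (12) in a larger family. Let $Z_j,Y_j\in\mathbb R^n$ be independent fields with paths $a_j,h_j$. Let $L$ be the vector of empirical laws of the $\sigma_j$, and put $G(L)=f\cdot L-M|L-\mu|^2$, where $M\ge0$. Define
$$H=\sum_j\Big[\log\varphi_{\Delta_j}\big(u_j-\sqrt t\,A_j\xi_{j'}-Z_j\big)+\xi_j\cdot Y_j-\tfrac12h_{jK}|\xi_j|^2\Big]+nG(L).$$
The reference law is either the uniform law on rearrangements of the given vectors, or the product law $\bigotimes_j\mu_j^{\otimes n}$.

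Let $\lambda$ be the vector consisting of $t$, the $\Delta_j$, the increments of the paths $a_j$ and $h_j$, and $f$. It has $O(K)$ coordinates. Put $F_n(\lambda)=n^{-1}\mathbf EX_0$. We always have $\Delta_j\ge\varepsilon$, and $t,\Delta_j,a_j,h_j,f$ are bounded independently of $K$.

Put $y_j=\nabla_{Z_j}H$. For two samples whose last common ancestor has depth $k$, put
$$R_j=\xi_j^1\cdot\xi_j^2/n,\qquad\hat R_j=y_j^1\cdot y_j^2/n .$$
Their means given $k$ are $r_{jk}=\mathbf E|\mathbf E_k\xi_j|^2/n$ and $\hat r_{jk}=\mathbf E|\mathbf E_ky_j|^2/n$. These increase with $k$, so $r_j$ and $\hat r_j$ are paths. With $\chi_j=|y_j|^2/n-1/\Delta_j$, Gaussian integration by parts gives
$$dF_n=\frac12\sum_j\mathbf E\Big\langle\Big(\frac{|\xi_{j'}|^2}n\,dt+da_{jK}+d\Delta_j\Big)\chi_j-(R_{j'}\,dt+da_{jk})\hat R_j-R_j\,dh_{jk}\Big\rangle+\mathbf EL\cdot df.\tag{13}$$

**Lemma 7.1:** *Under the tilted law, $\mathbf E|y_j|^2\le C_0n$, with $C_0$ independent of $h,K,M$. For each $c$, the variable $\Lambda=1+\sum_j(\|A_j\|^2+|Z_j|^2/n)$ has $\limsup_n\mathbf Ee^{c\Lambda}$ bounded independently of $K$. For fixed $K$, all moments of $\sum_k|z_k|^2/n$ are bounded, where the $z_k$ are the Gaussian vectors defining the fields.*

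**Proof:** Multiply the quadratic terms of the $\log\varphi_{\Delta_j}$ by $s\in[0,1]$. By the convexity in (R1), the tilted mean of $\sum_j\Delta_j|y_j|^2$ at $s=1$ is at most its value at $s=0$. There $A_j$ and $Z_j$ are independent of $\sigma$, which gives the first claim.

Let $\Lambda_0$ be defined like $\Lambda$, with the depth zero parts of all the fields in place of the $Z_j$. Let $H'$ be a small multiple of the squared norm of the remaining part of $Z_j$. By (R1), $X_0[H+H']-X_0[H]\le Cn\Lambda_0$, with $C$ independent of $K$. By (3), $H'$ exceeds $Cn\Lambda_0+ns$ with conditional probability at most $e^{-\zeta_1ns}$. This gives the second claim. The third follows in the same way from $H'=\frac14\sum_{k\ge1}|z_k|^2$. ∎

By (13), $F_n$ is Lipschitz in each coordinate, uniformly in $n,K,M$. Given $\lambda^\circ$, put
$$\bar F_n(\lambda^\circ)=\max\big\{F_n(\lambda)-K^5|\lambda-\lambda^\circ-K^{-2}\mathbf 1|^2:\ 0\le\lambda_i-\lambda_i^\circ\le2K^{-2}\big\},$$
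and call a maximizer a *regular point*. For large $K$, each of its coordinates is within $O(K^{-5})$ of the center of the cube. In particular all its increments are at least $K^{-2}/2$. The numbers $\bar F_n(\lambda^\circ)$, $F_n(\lambda^\circ)$ and $F_n(\lambda)$ agree up to $O(1/K)$.

**Proposition 7.2:** *Fix a large $K$. Along any sequence of regular points, as $n\to\infty$:*

*(a) each $n^{-1}\partial H/\partial\lambda_i$ has variance tending to zero under the tilted law;*

*(b) $\limsup_n\mathbf E\langle(R_j-r_{jk})^2+(\hat R_j-\hat r_{jk})^2\rangle\le CK^{-1/2}$.*

**Proof:** (a) Let $c=\partial_iF_n(\lambda)$. Maximality gives $F_n(\lambda+\delta e_i)-F_n(\lambda)\le c\delta+K^5\delta^2$ for small $\delta$ of either sign. The Gaussian Poincaré inequality gives $\operatorname{Var}X_0=O(n)$. By (3) and Markov's inequality,
$$n^{-1}\big(H(\lambda+\delta e_i)-H(\lambda)\big)\le c\delta+K^5\delta^2+o(1)$$
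in probability. The first two derivatives of $H/n$ have bounded moments, by Lemma 7.1. Dividing by $|\delta|$ and letting $\delta\to0$ after $n\to\infty$ proves (a).

(b) Consider one of the fields $Y_j$ or $Z_j$, with partial sums $W_0,\dots,W_K$ and variance increments $c_k$. Let $y$ be the gradient of $H$ in this field, so that $y=\xi_j$ or $y=y_j$. Put $m_k=\mathbf E_ky=\nabla X_k$, $T_k=y\cdot m_k/n$ and $r_k=\mathbf ET_k$. For $1\le k<K$ let
$$\Gamma_k=\frac2n\Big(\frac{\partial H}{\partial c_{k+1}}-\frac{\partial H}{\partial c_k}\Big)=\frac yn\cdot\Big(\frac{W_{k+1}-W_k}{c_{k+1}}-\frac{W_k-W_{k-1}}{c_k}\Big).$$
Integrate by parts in $W_k$, holding the other partial sums fixed. Since $y$ and $H$ depend only on $W_K$, we get
$$\mathbf E\Gamma_k\phi=\zeta_1\mathbf ET_k\phi-n^{-1}\mathbf E\,y\cdot\nabla_{W_k}\phi .$$
By (a) the left side tends to zero if $\phi$ is centered and bounded in $L^2$.

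Taking $\phi=T_{k-1}-r_{k-1}$ gives $\operatorname{Cov}(T_k,T_{k-1})\to0$. By Hölder's inequality and Lemma 7.1,
$$\operatorname{Var}T_k\le\mathbf E(T_k-T_{k-1})^2+o(1)\le C\sqrt{r_k-r_{k-1}}+o(1).$$
Taking $\phi=T_k-r_k$ gives $n^{-2}\mathbf E\,y\cdot\nabla^2X_k\,y\le C\zeta_1+o(1)$. Let $\mathsf C_k$ be the covariance matrix of $y$ under $\mathbf E_k$. Differentiating the recursion twice gives $\nabla^2X_k\succeq\zeta_{k+1}\mathsf C_k-I/\varepsilon$. Hence
$$n^{-2}\,\mathbf E\operatorname{tr}\mathsf C_k^2\le C/(k+1)+o(1).$$

For two samples that branch at depth $k$,
$$y^1\cdot y^2/n=T_k^1+T_k^2-\mathbf E_kT_k+(y^1-m_k)\cdot(y^2-m_k)/n .$$
The variance of this is therefore at most $C\sqrt{r_k-r_{k-1}}+C/(k+1)+o(1)$. The depths $0$ and $K$ have total weight $2\zeta_1$, and averaging over $k$ proves (b). ∎

## 8. Interpolation and the Cavity Computation

**Proposition 8.1:** *If $0\le q_j\le Q_j-\varepsilon$, then $\limsup f_n\le\sup_{h\le C_0}\mathcal P(q,h)$.*

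**Proof:** Use the uniform law on rearrangements, with $M=0$, and a large $K$ compatible with $q$. For $t\in[0,1]$ let $\lambda^\circ(t,h)$ have $f=0$ and
$$a_j=tb_{j'}+(1-t)q_{j'},\qquad\Delta_j=\varepsilon+(1-t)(Q_{j'}-\varepsilon-q_{j'K}).$$
Consider the continuous function
$$\Theta(t)=\max_{h\le C_0(1-t)}\Big\{\bar F_n(\lambda^\circ(t,h))+\frac12\sum_j\int h_j(q_j-b_j)\Big\}.$$

Start from a maximizer at time $t$. Decrease $t$ at unit speed and increase $h_{j'}$ at speed $\hat r_j$, keeping $\lambda-\lambda^\circ$ fixed. This is feasible because $\hat r_j$ is a path bounded by $C_0$. In (13) the coefficient of $\chi_j$ tends to zero as $n\to\infty$, so the objective changes at the rate
$$\frac12\sum_j\mathbf E\big\langle(R_{j'}+b_{j'}-q_{j'k})\hat R_j-R_{j'}\hat r_{jk}+\hat r_{jk}(q_{j'k}-b_{j'})\big\rangle+o(1).$$
This equals $\frac12\sum_j\mathbf E\langle(R_{j'}-r_{j'k})(\hat R_j-\hat r_{jk})\rangle+o(1)$. By Proposition 7.2 it is at least $-CK^{-1/2}-o(1)$, uniformly in $t$. Therefore $\Theta(1)\le\Theta(0)+CK^{-1/2}+o(1)$, and $\Theta(1)=f_n+O(1/K)$.

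At $t=0$ the sites interact only through the reference law. Let $\mu_j^n$ be the empirical law of $\sigma_j$. For any $f$, the uniform law on rearrangements is at most $n^{O(1)}$ times the product measure $(e^{f-\int fd\mu_j^n}\mu_j^n)^{\otimes n}$. By (5) and Lemma 3.1,
$$\Theta(0)\le\sup_{h\le C_0}\mathcal P(q,h)+O(1/K)+o(1).$$
Let $n\to\infty$ and then $K\to\infty$. ∎

**Proposition 8.2:** *For each constant $\bar h$, $\ \liminf f_n\ge\inf_{b_j\le q_j\le Q_j-\varepsilon}\ \sup_{h\le\bar h}\mathcal P(q,h)$.*

**Proof:** Use the product reference law. Let $\lambda^\circ$ have $t=1$, $\Delta_j=\varepsilon$, $a_j\equiv b_{j'}$, $h=0$ and $f=0$, and let $\lambda_n$ be a regular point. Limits are taken in the order $n\to\infty$, $K\to\infty$, $M\to\infty$. The sign $\approx$ denotes equality up to an error that vanishes after the first two.

There are polynomially many values of $L$, each with probability $e^{-nD(L|\mu)+O(\log n)}$. By the two facts following (12), $F_n(\lambda_n)\approx f_n+o_M(1)$. The same holds with $M/2$ in place of $M$. Since $F_n$ is convex in $M$, the mean $\bar L=\mathbf EL$ satisfies
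$$M|\bar L-\mu|^2\le M\,\mathbf E|L-\mu|^2\approx o_M(1).\tag{14}$$

The increment $(n+1)\bar F_{n+1}-n\bar F_n$ is at least $\mathcal I_n-O(1/K)$, where
$$\mathcal I_n=(n+1)F_{n+1}(\lambda_n)-nF_n(\lambda_n)=\mathbf E\log\Big\langle\int e^{H_{n+1}-H_n}\prod_jd\mu_j(\sigma_j^*)\Big\rangle .$$
Here $\sigma_j^*=(\xi_j^*,u_j^*)$ is a new site for player $j$. It suffices to bound $\mathcal I_n$ from below.

Build the larger matrix by bordering $A_j$ with a row $c_j$, a column $c_j'$ and a corner, all with $N(0,1/n)$ entries, and multiplying by $\sqrt{n/(n+1)}$. Since $|c_j'|\to1$, we have, up to an error tending to zero in probability,
$$\begin{aligned}H_{n+1}-H_n={}&-\frac tn\frac{\partial H}{\partial t}+G(L)+\nabla G(L)\cdot(\delta_{\sigma^*}-L)+\sum_j\log\varphi_{\Delta_j}\big(u_j^*-\sqrt t\,c_j\cdot\xi_{j'}-Z_j^*\big)\\&+\sum_j\Big[\sqrt t\,\xi_{j'}^*\,c_j'\cdot y_j-\frac{t\,\xi_{j'}^{*2}}{2\Delta_j}+\xi_j^*Y_j^*-\tfrac12h_{jK}\xi_j^{*2}\Big].\end{aligned}$$
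Lemma 7.1 supplies the moment bounds in (R3), uniformly in $K$. We may therefore make the following replacements, at the cost of an error $\approx0$.

1. In the displayed expression, $\lambda_n$ becomes $\lambda^\circ$.
2. By Proposition 7.2(a), applied to $f$, $\Delta_j$ and $t$, the quantities $L$, $\chi_j$ and $n^{-1}\partial H/\partial t$ become their means. By (13) the last mean is $\approx\frac12\sum_j\big(\mathbf E\chi_j\int\xi^2d\bar L_{j'}-\int r_{j'}\hat r_j\big)$.
3. The Gaussian processes $c_j\cdot\xi_{j'}$ and $c_j'\cdot y_j$ have covariances $R_{j'}$ and $\hat R_j$. By Proposition 7.2(b) they become fields on the tree with paths $r_{j'}$ and $\hat r_j$, plus noises that make up their variances. These noises are independent from sample to sample, so they are integrated inside $\langle\cdot\rangle$.

The old and new sites now interact only through $\alpha$, so by (R2) the recursion splits. Define new paths and numbers by
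$$q_j=b_j+r_j,\qquad h_{j'}=\hat r_j,\qquad Q_j'=b_j+\int\xi^2d\bar L_j+\varepsilon,$$
and put $f_{j'}^*=\nabla_{j'}G(\bar L)+\frac12\xi^2\,\mathbf E\chi_j$. Let $\Phi_j$ be the function $\Phi$ of Section 3 for the data $(\mu_j,Q'_{j'};q_{j'},h_j)$. We obtain
$$\mathcal I_n\approx\sum_j\Big[\Phi_j(f_j^*)-\int f_j^*d\bar L_j+\frac12\int h_jr_j\Big]-M|\bar L-\mu|^2.\tag{15}$$

Let $\mu_j'$ be the tilted law of $\sigma$ in $\Phi_j(f_j^*)$, and let $r'_{jk}=\mathbf E(\mathbf E_k\xi)^2$ there. The sites of the larger system are exchangeable. So in that system the law of $\sigma_j^*$ is the mean of $L_j$, and $\mathbf E\langle\xi_j^{*1}\xi_j^{*2}\psi(k)\rangle=\mathbf E\langle R_j\psi(k)\rangle$ for every $\psi$. Evaluate both sides by the same replacements, uniformly over $|\psi|\le1$. This gives
$$\mu_j'\approx\bar L_j,\qquad\int|r_j'-r_j|\approx0.\tag{16}$$

By (4), as a function of the second path, $\Phi_j(f_j^*)-\int f_j^*d\mu_j'$ lies above $\Psi(\mu_j',Q'_{j'};q_{j'},\cdot)-D(\mu_j'|\mu_j)$, and it touches at $h_j$. By (6) its gradient there is $-r_j'/2$. By Proposition 6.2, $h_j$ is then a global maximizer of
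$$h'\mapsto\Psi(\mu_j',Q'_{j'};q_{j'},h')+\frac12\int h'r_j'.$$
Insert this in (15), and use (14), (16) and Lemma 3.1. We conclude that $\mathcal I_n$ is at least $\sup_{h'\le\bar h}\mathcal P(\tilde q,h')$, where $\tilde q_j=\min(q_j,Q_j-\varepsilon)$, up to an error that vanishes in the three limits. ∎

**Proof of Theorem 3:** The constant $C_0$ depends only on $\ell$, $\varepsilon$, and bounds for the $b_j$ and the second moments. So both propositions extend to arbitrary $\mu_j$, by Lemma 3.1 and the Lipschitz property of $f_n$.

It remains to remove $\bar h$. Take nearly optimal paths $q^{\bar h}$ in Proposition 8.2, and let $\bar h\to\infty$ along a subsequence for which they converge in $L^1$ to monotone functions $q^\infty$. Choose paths $q$ with $b_j\le q_j\le q_j^\infty$ that are within $\eta$ of $q^\infty$ in $L^1$. The integral in (7) increases with $q$. By Lemma 3.1(b), for every $h$,
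$$\mathcal P(q,h)\le\liminf_{\bar h}\mathcal P(q^{\bar h},h)+C\eta\le\liminf f_n+C\eta,$$
with $C$ independent of $h$. Together with Proposition 8.1 this proves the theorem. ∎

## 9. Counting by Integration

Fix $\varepsilon\in(0,1)$. For $w=(w_j)_j$, let $\mathcal Z_n(w)$ and $f_n(w)$ be given by (12) with $\sigma_j=(x(w_j)-\mathbf 1,u(w_j))$ and with $1-\varepsilon$ in place of each $b_j$. For an $\ell$-tuple $\theta$ of profiles, let $P_\varepsilon(\theta)$ be the limit in Theorem 3 for the data $\mu_j$ and $b_j-\varepsilon$.

**Lemma 9.1:**

*(a) Uniformly over $|w|^2\le Cn$, $\ n^{-1}\log\mathcal Z_n(w)-f_n(w)\to0$ in probability.*

*(b) If $|w^n|^2=O(n)$ and the profiles of $w^n$ converge to $\theta$, then $\limsup f_n(w^n)\le P_\varepsilon(\theta)$. If the squared coordinates of $u(w^n)$ are uniformly integrable, then $f_n(w^n)\to P_\varepsilon(\theta)$.*

*(c) For $\ell=2$, $\ P_\varepsilon(\theta)\ge P(\theta)$, and $P_\varepsilon(\theta)\to P(\theta)$ as $\varepsilon\to0$.*

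**Proof:** (a) Up to permutations, the ball has a $\delta\sqrt n$-net with $e^{o(n)}$ points. Apply the two facts following (12).

(b) Remove from each $w_j^n$ the $m_n$ coordinates of largest absolute value. If $m_n/n\to0$ slowly enough, the remaining empirical laws converge in $W_2$. Round the removed values of $\sigma$ to integers, which changes $f_n$ by $o(1)$. They then have only $e^{o(n)}$ distinct placements, so by concentration we may fix one.

The removed columns of $A_j$ act as an independent Gaussian vector with variance tending to $b_{j'}-1$. This raises the variance $1-\varepsilon$ to $b_{j'}-\varepsilon$. The removed rows are independent of the rest and contribute a factor at most $e^{o(n)}$. By Jensen's inequality their contribution to $f_n$ is at least $-o(1)$ under the uniform integrability hypothesis. Theorem 3 applies to what remains.

(c) Replacing $b_j$ by $b_j-\varepsilon$ increases (7), and the second range in Theorem 3 lies in $(0,Q_j)$. So $P_\varepsilon\ge P$. Conversely, given $0<q_j<Q_j$ and small $\varepsilon$, use $q-\varepsilon$ in the first range. The integral in (7) is unchanged, and by Lemma 3.1(b) $\Psi$ changes by $O(\varepsilon)$, uniformly in $h$. ∎

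Return to two players. The vectors $A_j\mathbf 1$ are standard Gaussian and independent of the restrictions $A_j^\circ$ of $A_j$ to $\mathbf 1^\perp$. Write $A_j\mathbf 1=\sqrt{1-\varepsilon}\,g_j+\sqrt\varepsilon\,g_j'$ with independent standard Gaussian vectors. Then (1) becomes
$$T_j(w):=u(w_j)-A_j^\circ(x(w_{j'})-\mathbf 1)-\sqrt{1-\varepsilon}\,g_j=\sqrt\varepsilon\,g_j' .$$

On the cell of vectors $w$ with given supports $S$ of size $k$, the map $T$ is affine. In orthonormal bases its derivative is block triangular. The diagonal blocks are an identity and two Gaussian matrices of order $k-1$, namely the compressions of $A_j$ to the vectors with sum zero on $S_{j'}$ and on $S_j$.

Let $\mathcal W$ be a permutation invariant set of pairs $w$ with supports of equal size, and let $N(\mathcal W)$ count the equilibria in it. A change of variables on each cell gives
$$\mathbf E\big(N(\mathcal W)\,|\,A^\circ,g\big)=\int_{\mathcal W}|\det DT|\,\varphi_\varepsilon(T(w))\,dw,\qquad\int_{\mathcal W}\varphi_\varepsilon(T(w))\,dw=\int_{\mathcal W}\mathcal Z_n(w)\,dw.\tag{17}$$

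**Proposition 9.2:** *Let $C<\infty$ and $c>\Sigma(\theta)$. There is a neighborhood of $\theta$ such that, with high probability, at most $e^{cn}$ equilibria with $|w|^2\le Cn$ have their profiles in it.*

**Proof:** Let $\mathcal W$ be the corresponding set of pairs $w$. By Sanov's theorem, its volume has exponential rate at most $\mathrm{Ent}(\nu_1)+\mathrm{Ent}(\nu_2)$ in the limit as the neighborhood shrinks. The first integrand in (17) is at most $e^{O(n)}$, which settles the case where this entropy is $-\infty$.

Otherwise the $\nu_j$ have no atoms, so the relative sizes of the supports are close to $\rho_1$ and $\rho_2$. If these differ, $\mathcal W$ is empty. If they are equal, Lemma 5.2(a) bounds the rate of the determinant by $\rho\log(\rho/e)$, and Lemma 9.1 bounds that of $\mathcal Z_n(w)$ by $P_\varepsilon(\theta)$, both up to arbitrarily small errors. Choose $\varepsilon$ by Lemma 9.1(c), then the neighborhood, and apply Markov's inequality to (17). ∎

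**Proposition 9.3:** *If $0<c<\Sigma(\theta)$, then $N\ge e^{cn}$ with high probability.*

**Proof:** Let $k=\lfloor\rho n\rfloor$. For each player, draw $k-1$ positive parts $w_i-v$ and $n-k$ negative parts independently from their conditional laws under $\nu_j$. Add one positive part of size $\sqrt{(b_j-1)n}+O(1)$, take $v$ within $1/n$ of $v_j$, and rescale the positive parts by $1+o(1)$ so that they sum to $n$.

The typical outcomes and their permutations form a set $\mathcal W$ of volume at least $\exp(n\sum_j\mathrm{Ent}(\nu_j)-o(n))$. On it $|w|^2=O(n)$, the profiles tend uniformly to $\theta$, and the squares of the coordinates of $u$ are uniformly integrable. By Lemma 9.1, with high probability
$$\int_{\mathcal W}\varphi_\varepsilon(T(w))\,dw\ge d_k^{-1}e^{n\Sigma(\theta)-o(n)}.$$

Given $\delta>0$, take $\varepsilon$ so small that the region $|T(w)|>\delta\sqrt n/2$ contributes a negligible part of this integral, and that $\sqrt\varepsilon\,|g'|\le\delta\sqrt n/2$ with high probability. Since the $\nu_j$ have no atoms, all other points of $\mathcal W$ are $\delta$-approximate equilibria, for a constant $C$ and a function $\omega$ that depend only on $\theta$.

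A single cell contributes at most $\prod_i\min(1/s_i,C\sqrt{n/\varepsilon})$, where the $s_i$ are the singular values of $DT$. The product of all but the $2i_0$ smallest of them is at least the volume spanned by any $2n-2i_0$ rows. By Lemma 5.2(b), the contribution of a cell is therefore at most $d_k^{-1}e^{2\eta n}$. So at least $e^{(\Sigma(\theta)-3\eta)n}$ cells contain $\delta$-approximate equilibria. As $\eta$ is arbitrary, Theorem 2 completes the proof. ∎

We can now prove Theorem 1, given that $\Sigma^*>0$. For small $\delta$, at most $e^{\Sigma^*n/2}$ pairs of supports have size below $\delta n$. For a larger pair of supports, the only candidate for $x_j$ spans the kernel of a Gaussian matrix, so its direction is uniform on the sphere. After normalization it has $|x_j|^2/n>\bar Q$ with probability at most $(C/\sqrt{\delta\bar Q})^{\delta n}$. For large $\bar Q$ this beats the number of pairs.

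Thus, with high probability, all equilibria with large supports have $|w|^2\le Cn$ and profiles in a fixed compact set. Cover this set by finitely many neighborhoods from Proposition 9.2. This gives the upper bound in (a), and Proposition 9.3 gives the lower bound. Covering only the part outside $O$ gives (b).

## 10. The Rate Is Positive

We first count the solutions of one player's conditions when the opponent's support is prescribed.

**Lemma 10.1:** *There are $\rho,c,C>0$ with the following property, where $k=\lfloor\rho n\rfloor$. With high probability there are at least $e^{cn}$ mixed strategies $x$ with support $\{1,\dots,k\}$ and $|x|^2\le Cn$ such that $A_1x$ has exactly $k$ maximal coordinates.*

**Proof:** We look for positive vertices of the almost surely simple polyhedron $\Pi=\{y\in\mathbb R^k:Gy\le\mathbf 1\}$, where $G$ is the standardized $n\times k$ block of $A_1$.

Put $\psi(s)=\mathbf E(g-s)_+^2$ for a standard Gaussian $g$. Gordon's inequality [Gor88] bounds a quantity $\min_y\max_\lambda\{\lambda\cdot Gy+\phi(y,\lambda)\}$, over sets of unit vectors, from below in probability by the same quantity with $\lambda\cdot Gy$ replaced by $\lambda\cdot g+y\cdot g'$, up to an error $o(\sqrt n)$. Here $g,g'$ are standard Gaussian vectors. It has two standard consequences, each holding with high probability for $s,s',r>0$.

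- If $\psi(s)>\rho$, no unit vector has $Gy\le s\mathbf 1$, so $\Pi$ lies in the ball of radius $1/s$. The comparison quantity is $|(g-s)_+|-|g'|$.
- Let $e$ be a fixed unit vector. If $(1+r^2)\psi(s'/\sqrt{1+r^2})<r^2\rho$, there is $y'\perp e$ with $|y'|\le r$ and $G(e+y')\le s'\mathbf 1$. After exchanging minimum and maximum, the comparison quantity is $r|g'|-|(Ge+rg-s')_+|$.

So the vertex maximizing $e\cdot y$ makes an angle with $e$ whose cosine is at least $s/s'$. As $\rho\to0$ we can arrange that $s/s'\to(1+r^2)^{-1/2}$. For small $\rho$, therefore, each fixed direction is with high probability as close as we please to the direction of a vertex.

There are $e^{c_1k}$ unit vectors in $\mathbf 1^\perp$ with inner products at most $1/20$ in absolute value, where $c_1>0$ is absolute. Put $e_0=\mathbf 1/\sqrt k$. Choose $r_1>0$ so small that a uniform unit vector $e\perp\mathbf 1$ satisfies $e_0+2r_1e>0$ with probability at least $e^{-c_1k/10}$. This is possible, as one sees by requiring all coordinates of a Gaussian vector to be bounded by a large constant.

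Apply the previous paragraph to the directions $e_0+r_1e$, with $e$ in our nearly orthogonal family. For small $\rho$, with high probability, we obtain $\frac12e^{c_1k}$ vertices proportional to $e_0+t_ie_i$. Here $0<t_i\le2r_1$, and the $e_i\perp\mathbf 1$ are unit vectors with $|e_i\cdot e_l|\le1/10$ for $i\ne l$.

Now rotate $\Pi$ by an independent Brownian motion $O_\tau$ on the rotation group of $\mathbf 1^\perp$. This does not change its law. Let $p_i(\tau)$ be the conditional probability that the $i$th vertex is positive at time $\tau_1$, where $\tau_1$ is so large that $p_i(0)\ge e^{-c_1k/9}$. Since $p_i$ depends only on $\hat e_i=O_\tau e_i$, its logarithmic gradient has the form $a_i=\mathbf v_i\hat e_i^T-\hat e_i\mathbf v_i^T$ with $\mathbf v_i\perp\hat e_i$.

In the notation of Lemma 5.1, if $\mathcal Z\ge100$ then $\|\langle\hat e\hat e^T\rangle\|^2\le\frac1{100}+\frac1{100}$. Hence
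$$|\langle a\rangle|^2\le4\,\|\langle\hat e\hat e^T\rangle\|\,\langle|\mathbf v|^2\rangle\le\tfrac12\langle|a|^2\rangle .$$
The lemma applies with $\beta=4$ and no error term. With high probability at least $e^{c_1k/2}$ of the vertices are positive at time $\tau_1$. They remain close in direction to $e_0$, which gives the bound on $|x|$. ∎

**Proposition 10.2:** $\Sigma^*>0$.

**Proof:** For $w\in\mathbb R^n$ such that $x(w)$ has support of size $k$, let $\tilde x(w)$ be $x(w)$ with its support moved, in order, onto $\{1,\dots,k\}$. The strategies in Lemma 10.1 give $e^{cn}$ solutions of
$$u(w)=A_1\tilde x(w),\qquad|w|^2=O(n).\tag{18}$$
Let $\tilde{\mathcal Z}_n(w)$ be the average, over permutations of $w$, of
$$\varphi_\varepsilon\big(u(w)-A_1(\tilde x(w)-\mathbf 1)-\sqrt{1-\varepsilon}\,g_1\big),$$
and put $\tilde f_n(w)=n^{-1}\mathbf E\log\tilde{\mathcal Z}_n(w)$.

Consider a cycle of even length $\ell$ in which every player has the vector $w$. By Jensen's inequality, deleting the factor of player $\ell$ from (12) raises $f_n$ by at most a constant independent of $\ell$. Next average over the arrangement of $u_1$, and over the arrangement of $x_2$ within its support. This produces a factor that depends only on the support of $x_2$, has the law of $\tilde{\mathcal Z}_n(w)$ for each such support, and is independent of the later factors. By Jensen's inequality it contributes at least $\tilde f_n(w)$. Continuing along the chain gives
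$$f_n(w,\dots,w)\ge(\ell-1)\tilde f_n(w)-C .$$

Suppose that the profiles of $w^n$ converge to $\vartheta$. Restricting the infimum in Theorem 3 to families of paths of period two in $j$ gives $P_\varepsilon(\vartheta,\dots,\vartheta)\le\frac\ell2P_\varepsilon(\vartheta,\vartheta)$. Apply Lemma 9.1(b) and let $\ell\to\infty$ to get
$$\limsup\tilde f_n(w^n)\le\tfrac12P_\varepsilon(\vartheta,\vartheta).$$

The proof of Proposition 9.2 now applies to (18), with one entropy and one Gaussian determinant in place of two. It bounds the exponential rate of the number of solutions near $\vartheta$ by $\frac12\Sigma(\vartheta,\vartheta)$, up to an arbitrarily small error. By compactness and Lemma 10.1, $c\le\Sigma^*/2$. ∎

This completes the proof of Theorem 1.
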